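\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}

\title{Minimal $v_n$-periodicity at the prime 2 and the $X(m)$-resolution}
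\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Davis and Mahowald found a $2$-local finite complex with a $v_1$-self map of period one, and Bhattacharya and Egger found one with a $v_2$-self map of period one. We show that such complexes exist at every height, which answers a question of Bhattacharya and Egger. The main step concerns arbitrary maps out of a finite spectrum: a map of Adams--Novikov filtration at least $2$ becomes null after smashing with a suitable torsion-free finite complex. We prove this in the Adams resolution based on Ravenel's spectrum $X(m)$, where complexes cut out by Steinberg modules do the work that the complex $Z$ does in the $\tmf$-resolution. We also deduce that a map of finite spectra which is zero in $K(n)$-homology is annihilated by some telescope of height $n$, and that every primitive in the complex bordism of a homotopy commutative ring spectrum has a spherical power.
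\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{The period of a $v_n$-self map}

Let $W$ be a $p$-local finite spectrum of type $n\ge 1$. By the periodicity theorem of Hopkins and Smith \cite{HS}, for some $k\ge1$ there is a map
$$ v:\Sigma^{k|v_n|}W\to W, \qquad |v_n|=2p^n-2, $$
which induces multiplication by $v_n^k$ on $K(n)_*W$ and is nilpotent on $K(i)_*W$ for $i\neq n$. We call $v$ a \emph{$v_n^k$-self map}, and $k$ its \emph{period}.\footnote{It is essential that $K(n)_*v$ be this scalar. A companion matrix turns any $v_n^k$-self map into a $K(n)$-equivalence of degree $|v_n|$ on a wedge of $k$ suspensions of $W$.} The period fixes the spacing of the families that $v$ produces in the stable stems. Hopkins and Smith replace $v$ by a power of itself at several points of their argument, and one would like to know whether this is unavoidable. Bhattacharya and Egger raised the following problem in \cite[Sec.~1]{BE}, and took up its $2$-primary case.

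\begin{namedtheorem}[Question]
Fix $p$ and $n$. How small can the period of a $v_n$-self map be, if one is free to choose the type $n$ complex?
\end{namedtheorem}

\subsection*{Heights 1 and 2}

Take $p=2$. The least period on the mod $2$ Moore spectrum $M(2)$ is $4$, but Davis and Mahowald \cite{DM} showed that $M(2)\wedge C\eta$ has a $v_1^1$-self map. At height $2$, the least period is $32$ on both $M(1,4)$ and $A_1$ \cite{BHHM}, \cite{BEM}. Bhattacharya and Egger \cite{BE} reached period one with a complex $Z$ whose cohomology is $A(2)/\!/E[Q_2]$.

Beaudry, Behrens, Bhattacharya, Culver and Xu \cite{BBBCX} made it clear why $Z$ behaves so well. Its Morava $E$-homology is free over the quaternion subgroup $Q_8$ of the stabilizer group, and is coinduced from an open subgroup. As a result, the $v_2$-periodic part of the $\tmf$-resolution of $Z$ is governed by the cohomology of that smaller group. They establish a vanishing line for this connective resolution, and they use the resolution to rule out the differentials in the $E(2)$-local Adams--Novikov spectral sequence.

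\subsection*{Attempts at larger heights}

The modules $A(n)/\!/E[Q_n]$ cannot be handled in the same way for $n\geq3$, where there is no spectrum with cohomology $A/\!/A(n)$. To our knowledge, no $2$-local complex of type $n\ge3$ was known to have period one; see \cite{Morris} for a recent account of the known examples. At odd primes the search has centered on the Smith--Toda complexes $V(n)$. These exist for $n\le3$ and $p>2n$ \cite{Toda}, for $n=4$ and $p\ge11$ \cite{Ang}, and for each $n$ at some prime depending on $n$ \cite{OAI}. At a fixed prime they eventually fail to exist \cite{Nave}, and at $p=2$ this happens already for $V(1)$. The general periodicity theorems of Burklund, Hausmann, Levy and Meier \cite{BHLM} produce self maps only up to taking powers.

\subsection*{Main results}

\emph{We answer the question at the prime $2$, for all heights.}

\begin{namedtheorem}[Period one theorem (Theorem~\ref{thm:period})]
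For every $n\ge1$ there is a $2$-local finite spectrum of type $n$ which admits a $v_n^1$-self map.
\end{namedtheorem}

We do not compute the obstructions to such a map. Instead we show that obstructions of this kind can always be removed by enlarging the complex. The statements below, and all of the proofs, are valid at any prime. Call a finite spectrum $X$ \emph{admissible} if $H_*(X;\Zp)$ is non-zero and torsion-free. Smashing with an admissible complex does not change the type.

\begin{namedtheorem}[Annihilation theorem (Theorem~\ref{thm:ann})]
Let $f$ be a map with finite source and Adams--Novikov filtration at least $2$. Then $f\wedge 1_X$ is null for some admissible $X$.
\end{namedtheorem}

The bound on the filtration is sharp: no non-zero $2$-local finite complex annihilates $2$ or $\eta$ (Remark~\ref{rmk:sharp}). Once $v_n$ is inverted, these exceptions disappear.

\begin{namedtheorem}[Telescopic annihilation theorem (Theorem~\ref{thm:tel})]
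Let $f$ be a map of finite spectra with $K(n)_*f=0$. Then there is a type $n$ complex $W$, with telescope $\widehat W$, such that $f\wedge 1_{\widehat W}$ is null.
\end{namedtheorem}

The nilpotence theorem \cite{DHS}, \cite{HS} gives these conclusions for a large smash power of $f$. Here they hold for $f$ itself.

The method resembles that of \cite{BBBCX} in two places. First, the role of $\tmf$ is played by Ravenel's spectrum $X(m)$, that of $Q_8$ by a Frobenius kernel, and that of $Z$ by a complex whose homology is free over that kernel. The resulting vanishing line disposes of all maps of $X(m)$-filtration at least $m^3$, \emph{whatever the dimension of their source}. This leaves finitely many filtrations, and we remove them one at a time by computing a single differential. Second, we use an open subgroup of the stabilizer group to build a $K(n)$-local analog of $Z$. Because the telescope conjecture is false \cite{BHLS}, there is no formal way to pass from this local object to a finite complex. The annihilation theorem provides the passage.

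Several ideas are borrowed. Splitting smash powers by idempotents to get vanishing lines is due to J.~Smith \cite[App.~C]{Orange}, following Mitchell's use of the Steinberg idempotent \cite{Mitchell}. Vanishing lines in $X(m)$-resolutions are central to \cite{DHS}. The use of large Steinberg modules to split extensions goes back to Haboush \cite{Haboush}; see also \cite{CPSK} and \cite{CEH}.

Our last result complements the nilpotence theorem, which describes the kernel of the Hurewicz map, with a statement about its image.

\begin{namedtheorem}[Spherical power theorem (Theorem~\ref{thm:power})]
If $Q$ is a homotopy commutative and associative ring spectrum, then every homogeneous primitive in $MU_*Q$ has a power in the image of $\pi_*Q$.
\end{namedtheorem}

For structured ring spectra, descent of this kind is part of forthcoming work of Burklund, which is described in \cite{BHLM}. Our contribution to this statement is that no structure beyond the homotopy category is needed.

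\subsection*{Future directions}

Our complexes are very large, and we neither describe their cells nor compute their homotopy groups. It would be useful to have a small example at height $3$. We do not know whether the complexes can be chosen so that their $K(n)$-local Adams--Novikov spectral sequences collapse, as happens for $Z$. Nor do we know whether $X$ in the annihilation theorem can be taken to have only even cells.

\subsection*{Conventions}

\begin{itemize}
\item All spectra are localized at a prime $p$, and $S$ is the sphere.
\item $DA$ is the dual of a finite spectrum $A$, and $\End A=DA\wedge A$.
\item For a ring spectrum $R$, the fiber of the unit is $I_R\to S$. A map $A\to B$ has \emph{$R$-filtration $\ge s$} if it factors through $I_R^{\wedge s}\wedge B\to B$.
\item A map $f$ is \emph{negligible} if $f\wedge1_X$ is null for some admissible $X$.
\end{itemize}
Admissible complexes are closed under smash products. So if $f\wedge 1_X$ is negligible for an admissible $X$, then so is $f$.

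\subsection*{Organization of the paper}

Section~\ref{sec:background} collects the results that we quote. In Section~\ref{sec:vanishing} we establish the vanishing line. In Section~\ref{sec:diff} we compute the differential and prove the annihilation theorem. Section~\ref{sec:tel} treats telescopes, and the self maps are constructed in Section~\ref{sec:self}. In Section~\ref{sec:hurewicz} we turn to the Hurewicz image.

\section{Background}\label{sec:background}

\subsection{The spectra $X(m)$}\label{sec:Xm}

Let $m\ge2$, and let $R=X(m)$ be the Thom spectrum of $\Omega SU(m)\to\Omega SU\simeq BU$. We use the following facts from \cite[Sec.~1]{DHS}. The ring spectrum $R$ is homotopy commutative and associative, it is connective and of finite type with only even cells, and $MU=\colim_m X(m)$. There is an orientation $x\in \widetilde R^2\CP^m$, and
$$ R_*R=R_*[b_1,\dots,b_{m-1}],\qquad |b_i|=2i, $$
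where the two orientations of $R\wedge R$ are related by $x_R=x_L+b_1x_L^2+\dots+b_{m-1}x_L^m$.

The coproduct on the $b_i$ is therefore composition of power series. Thus $\Zp[b_1,\dots,b_{m-1}]$ is the coordinate ring of a graded group scheme $\Gamma$, and $R_*R$ is a split Hopf algebroid. An $R_*R$-comodule $M$ is in particular a graded $\Gamma$-module, and the two cobar complexes agree:
\begin{equation}\label{eq:split}
\Ext^{s,t}_{R_*R}(R_*,M)\cong H^s(\Gamma;M)_t.
\end{equation}
We have $\widetilde R_*\CP^m=R_*\otimes\Zp^m$, where $\Zp^m$ is the $\Gamma$-submodule spanned by the basis dual to $x,\dots,x^m$. Its matrix coefficients generate the coordinate ring, so $\Gamma\to GL_m$ is a closed embedding.

Let $I_k$ be the fiber of the map from $S$ to the $2k$-skeleton of $R$, for $k\geq1$. Then $I_R=\colim_k I_k$, and $I_R$ has no cells below dimension $1$. The Atiyah--Hirzebruch spectral sequence for $R_*R$ collapses, and hence so do those of the skeleta. Consequently $R_*I_k$ is a free $R_*$-module on generators of odd degree.

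\subsection{Adams spectral sequences}\label{sec:ASS}

Let $R$ be $X(m)$ or $MU$, and let $E_r^{s,t}(T)$ be the $R$-based Adams spectral sequence of $T$. For finite $A$ put $E_r(A,B)=E_r(DA\wedge B)$. If $R_*A$ is free, then $E_2(A,B)=\Ext_{R_*R}(R_*A,R_*B)$. We need three standard properties.
\begin{enumerate}
\item[(A1)] The maps $A\to B$ of filtration $\ge s$, modulo those of filtration $\ge s+1$, embed naturally in $E_{s+1}^{s,s}(A,B)$. A class in $R_*T$ survives to $E_r^{0,*}$ if and only if it lifts to $\pi_*(S/I_R^{\wedge r}\wedge T)$.
\item[(A2)] There are pairings $E_r(T)\otimes E_r(T')\to E_r(T\wedge T')$ which satisfy the Leibniz rule and which are the usual products at $E_2$ \cite[Thm.~2.3.3]{Green}. Together with evaluation maps, they give products $\otimes$ and $\circ$ on the groups $E_r(A,B)$, and these also satisfy the Leibniz rule.
\item[(A3)] The groups $E_2^{s,*}(T)$ are torsion for $s>0$, and $\pi_*T\to E_2^{0,*}(T)$ has torsion kernel and cokernel. This holds because the rationalization of $T$ is an $R$-module.
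\end{enumerate}

\subsection{Steinberg modules}

Throughout, $GL_d$ is regarded as a group scheme. For any commutative ring $k$, the map
\begin{equation}\label{eq:SW}
k[\Sigma_N]\to\End_{GL_d}\big((k^d)^{\otimes N}\big)
\end{equation}
is surjective \cite[Thm.~4.1]{dCP}.

For $d,r\ge1$ put $q=p^r$, $\lambda=(q-1)(d,d-1,\dots,1)$ and $N=(q-1)d(d+1)/2$. Let $\St_{d,r}$ be the simple $GL_d$-module over $\FF_p$ of highest weight $\lambda$. Up to a power of the determinant, this is the $r$th Steinberg module. It is both the Weyl module and the induced module of weight $\lambda$ \cite[II.3.18--19]{Jantzen}.

\begin{prop}\label{prop:St}\leavevmode
\begin{enumerate}
\item $\St_{d,r}$ is injective over every closed subgroup scheme of the $r$th Frobenius kernel of $GL_d$.
\item There is an idempotent $e_{d,r}\in\Zp[\Sigma_N]$ with $e_{d,r}(\FF_p^d)^{\otimes N}\cong\St_{d,r}$ and $e_{d,r}(\FF_p^{d-1})^{\otimes N}=0$.
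\item If $M$ is a finite dimensional $GL_d$-module over $\FF_p$, then $H^1(GL_d;M\otimes\End\St_{d,r})=0$ for all sufficiently large $r$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For the Frobenius kernel itself this is \cite[II.10.2]{Jantzen}. Restriction from a finite group scheme to a closed subgroup preserves injectives.

(2) The indecomposable summands of $(\FF_p^d)^{\otimes N}$ are the tilting modules indexed by the $p$-regular partitions of $N$ with at most $d$ parts \cite[Sec.~4]{Erdmann}. The module $\St_{d,r}$ is tilting, and $\lambda$ has distinct parts, so $\St_{d,r}$ is a summand. By (\ref{eq:SW}) its projector lifts to an idempotent of $\FF_p[\Sigma_N]$. This lifts to $\Zp[\Sigma_N]$, which is semiperfect because $\QQ$ is a splitting field for $\Sigma_N$ (see \cite[Thm.~30.18]{CR}). Finally, $\St_{d,r}$ is the tensor product of $\det^{q-1}$ with a polynomial representation. So the last coordinate of each of its weights is positive, which gives the second assertion.

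(3) For large $r$, the weight $\lambda+\mu$ is dominant for every weight $\mu$ of $M$. By the tensor identity and Kempf vanishing \cite[II.4.5]{Jantzen}, $M\otimes\St_{d,r}$ is then filtered by induced modules. There is no $\Ext^1$ from a Weyl module to an induced module \cite[II.4.13]{Jantzen}.
\end{proof}

We write $\bar e_{d,r}$ for the image of $e_{d,r}$ under $g\mapsto\mathrm{sgn}(g)g$. It plays the same role for modules concentrated in odd degrees, on whose tensor powers $\Sigma_N$ acts with Koszul signs.

\subsection{Chromatic localizations}\label{sec:loc}

Fix $n\ge1$. Let $L_n$ be $E(n)$-localization and $L_n^f$ the finite localization \cite{Miller}. Both are smashing, and $L_n^fS\to L_nS$ is an $MU$-equivalence (see \cite[Sec.~3]{Barthel}). One can write
\begin{equation}\label{eq:Salpha}
L_n^fS=\colim_\alpha S_\alpha,
\end{equation}
a filtered colimit of finite spectra under $S$ in which each $S\to S_\alpha$ is an $L_n^f$-equivalence. If $W$ is finite of type $n$, then $L_n^fW$ is the telescope $\widehat W$, and $L_nW=L_{K(n)}W$. Every small object of the $K(n)$-local category is a retract of such an $L_nW$ \cite[Thm.~8.5]{HSt}.

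Let $E_n$ be the Morava $E$-theory of the Honda formal group, and choose a cofinal sequence $U_1\supset U_2\supset\cdots$ of open normal subgroups of the extended stabilizer group $\GG_n$. The spectra $E_n^{hU_i}$ are $K(n)$-local commutative $S$-algebras, and $\colim_i E_n^{hU_i}\to E_n$ is a $K(n)$-equivalence \cite{DH}. Each $E_n^{hU_i}$ is a finite Galois extension of the $K(n)$-local sphere, and so is $K(n)$-locally dualizable \cite[Thm.~5.4.4, Prop.~6.2.1]{Rognes}.

\section{The vanishing line in the $X(m)$-resolution}\label{sec:vanishing}

In this section and the next, $R=X(m)$, and filtration means $R$-filtration. Here we deal with maps of high filtration.

For $r\ge1$ let $q=p^r$ and $N=(q-1)m(m+1)/2$, and define
$$ X_r:=e_{m,r}\,(\Sigma^\infty\CP^m)^{\wedge N}. $$
This complex is admissible, and its cells lie in dimensions $2N$ through $2mN$.

\begin{prop}\label{prop:line}
If $T$ is a finite spectrum with no cells below dimension $c$, then
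$$ E_2^{s,t}(X_r\wedge T)=0\qquad\text{for } t<2qs+2N+c. $$
\end{prop}

\begin{proof}
Put $P=e_{m,r}(\Zp^m)^{\otimes N}$, a graded $\Gamma$-module in degrees $\ge 2N$. Then $R_*(X_r\wedge T)\cong P\otimes R_*T$, with the diagonal action of $\Gamma$. The elements of $R_*T$ of degree at most $i$ form a $\Gamma$-submodule. The successive quotients are trivial modules, finitely generated over $\Zp$, in degrees $i\ge c$. By (\ref{eq:split}) it suffices to show that $H^s(\Gamma;P)_t$ and $H^s(\Gamma;P/p)_t$ vanish for $t<2qs+2N$. The first group is finitely generated and its reduction mod $p$ embeds in the second, so we need only consider the second.

Now work over $\FF_p$, and let $\Gamma_r$ be the $r$th Frobenius kernel of $\Gamma$. By Proposition~\ref{prop:St}(1), $P/p=\St_{m,r}$ is injective over $\Gamma_r$. The Hochschild--Serre spectral sequence gives
$$ H^s(\Gamma;P/p)\cong H^s\big(\Gamma/\Gamma_r;(P/p)^{\Gamma_r}\big). $$
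The coordinate ring of $\Gamma/\Gamma_r$ is $\FF_p[b_1^q,\dots,b_{m-1}^q]$, whose augmentation ideal begins in degree $2q$. So the $s$th term of the reduced cobar complex is zero below degree $2qs+2N$.
\end{proof}

The reciprocal of the slope of this line and the width of $X_r$ both grow linearly in $q$. That is why the bound in the next statement does not depend on $F$.

\begin{cor}\label{cor:high}
If $F$ is finite, every map $h:F\to S$ of filtration $\ge m^3$ is negligible.
\end{cor}

\begin{proof}
Let $a$ be the dimension of $F$, and choose $r$ with $q>a$. Apply Proposition~\ref{prop:line} to $T=DX_r\wedge DF$, with $c=-2mN-a$. Since $2(m-1)N=(q-1)(m^3-m)$, for $s\ge m^3$ we have
$$ (2qs+2N+c)-s=(2q-1)s-(q-1)(m^3-m)-a\ge qm^3-a>0. $$
Thus $E_2^{s,s}(F\wedge X_r,X_r)=0$ for all $s\ge m^3$. By (A1), $h\wedge1_{X_r}$ has arbitrarily high filtration. Since $I_R^{\wedge s}$ has no cells below dimension $s$, this map is null.
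\end{proof}

\section{Computation of the first differential}\label{sec:diff}

The aim of this section is to raise the filtration of a map from $s$ to $s+1$, for any $s\geq2$, by smashing with an admissible complex.

\subsection{Overview of the strategy}

Let $Y$ be the cofiber of a map $h:F\to S$ of filtration $s\ge2$. The map $h\wedge1_X$ is null exactly when $X\to Y\wedge X$ has a retraction. We look for a retraction which survives to $E_{s+1}$.

The comodule $R_*Y$ splits. The splitting supports a differential $d_s$, which acts on smash powers of $Y$ like a family of partial derivatives. We will cut $X$ out of such a smash power so that its homology resembles a truncated polynomial ring. Multiplication by the variables then gives the retraction.

\subsection{The algebra of the splitting}

Let $L$ be a graded free $\Zp$-module with homogeneous basis $l_1,\dots,l_d$, where $d\geq1$ and all the $l_i$ have the same parity. Let $J=\Zp\oplus L$, with inclusions and projections
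$$ u:\Zp\to J,\qquad \sigma:L\to J,\qquad \rho:J\to\Zp,\qquad \kappa:J\to L. $$
We also write $u$ for the element $u(1)$.

A \emph{word} is a tensor product, possibly empty, of copies of $J$ and $L$. A map between words is \emph{natural} if it is obtained from $u$, $\sigma$, $\rho$, $\kappa$, identity maps and the symmetry isomorphisms (with Koszul signs) by tensor products, composites and linear combinations.

The group $G=GL(L)$ acts on words. Natural maps decompose each word into a sum of tensor powers $L^{\otimes i}$. We call $i$ the \emph{weight}; it is detected by the center of $G$. By (\ref{eq:SW}),
\begin{equation}\label{eq:natural}
\parbox{0.82\textwidth}{the $G$-maps between words are the natural maps, and every $G$-map between their reductions mod $p^j$ is the reduction of a natural map.}
\end{equation}

For each word $A$ define a natural map $\partial_A:A\to L\otimes A$. It is zero on $\Zp$ and on $L$, it is $(1\otimes u)\kappa$ on $J$, and
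$$ \partial_{A\otimes B}=\partial_A\otimes1+(\tau\otimes1)(1\otimes\partial_B), $$
where $\tau$ is the symmetry that moves $L$ to the front. Write $\partial_A(a)=\sum_i l_i\otimes\partial_ia$. The operators $\partial_i$ are graded derivations with the parity of $L$. They lower weight by one, and on $J$ they are given by $\partial_il_k=\delta_{ik}u$ and $\partial_iu=0$. For a weight-preserving map $f:A\to B$ put
$$ \nabla f:=\partial_Bf-(1\otimes f)\partial_A\;:\;A\to L\otimes B. $$
Then $\nabla f=0$ if and only if $f$ commutes with every $\partial_i$.

\begin{prop}\label{prop:alg}
For every $j\ge1$ there are a word $A=J^{\otimes N}\otimes L^{\otimes N'}$, an idempotent $e\in\Zp[\Sigma_N\times\Sigma_{N'}]$ with $eA\ne0$, and a natural map $f:J\otimes A\to A$, such that
$$ f\circ(u\otimes1_A)\equiv e\qquad\text{and}\qquad\nabla f\equiv0\pmod{p^j}. $$
\end{prop}

We first solve this problem without asking for naturality.

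\begin{lem}\label{lem:noneq}
For every $j\ge1$ there are an idempotent $e_1\in\Zp[\Sigma_N]$, for some $N$, with $P:=e_1J^{\otimes N}\neq0$, and a weight-preserving map $f_1:J\otimes P/p^j\to P/p^j$ which commutes with the $\partial_i$ and satisfies $f_1(u\otimes y)=y$.
\end{lem}

\begin{proof}
The conditions are homogeneous for the weight. So any solution may be replaced by its weight-preserving component.

\emph{Case 1: $L$ is even.} Put $q=p^j$ and $e_1=e_{d+1,j}$. Let $\VV\cong\GG_a^d\subset GL(J)$ be the group of transformations $u\mapsto u$, $l_i\mapsto l_i+t_iu$. Its coaction $\psi:P\to P[t_1,\dots,t_d]$ is $\exp(\sum t_i\partial_i)$, so it carries $\partial_i$ to $\partial/\partial t_i$.

By Proposition~\ref{prop:St}(1), $P/p$ is injective over the $j$th Frobenius kernel of $\VV$. That group is unipotent, so $P/p$ is cofree. This means that there is a linear map $\bar c:P/p\to\bar C$ for which $\bar c\psi$ is an isomorphism $P/p\cong\bar C[t_1,\dots,t_d]/(t_1^q,\dots,t_d^q)$. Lift $\bar c$ to a map $c:P\to C$ of free $\Zp$-modules. By Nakayama's lemma, $c\psi$ gives an isomorphism
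$$ P/q\cong C[t_1,\dots,t_d]/(q,t_1^q,\dots,t_d^q). $$
The ideal on the right is stable under $\partial/\partial t_i$, and this operator corresponds to $\partial_i$. Define
$$ f_1(u\otimes y)=y,\qquad f_1(l_k\otimes y)=t_ky. $$
The identity $\partial_i(t_ky)=\delta_{ik}y+t_k\partial_iy$ says that $f_1$ commutes with $\partial_i$.

\emph{Case 2: $L$ is odd.} Now the $\partial_i$ anticommute and square to zero, so they define an action of an exterior algebra $\Lambda$ over $\Zp$. It suffices to find $P\ne0$ with $P/p$ free over $\Lambda/p$. For then $P$ is free over $\Lambda$, so is $L\otimes P$, and the sequence of $\Lambda$-modules
$$ 0\to P\to J\otimes P\to L\otimes P\to0 $$
splits.

If $p=2$, take $e_1=e_{d+1,1}$. There are no signs mod $2$, so $P/2=\St_{d+1,1}$. Modules over the first Frobenius kernel of $\VV$ are the same as modules over $\FF_2[\partial_1,\dots,\partial_d]/(\partial_i^2)=\Lambda/2$. Hence $P/2$ is free by Proposition~\ref{prop:St}(1).

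If $p$ is odd, take $e_1=\bar e_{d,1}$, so that $P\supset e_1L^{\otimes N}\neq0$. Let $\partial$ be a non-zero $\overline\FF_p$-linear combination of the $\partial_i$. The Margolis homology of $J\otimes\overline\FF_p$ with respect to $\partial$ is odd and has dimension $d-1$. By the K\"unneth formula and Proposition~\ref{prop:St}(2), the Margolis homology of $P\otimes\overline\FF_p$ is zero. Over an algebraically closed field, a finite dimensional graded module over an exterior algebra is free if it is acyclic for every non-zero linear form \cite[Thm.~3.1]{AAH}. We apply this with the weight grading.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alg}]
Take $P$ as in the lemma. Let $M$ be the module of weight-preserving maps $g:J\otimes P/p^j\to P/p^j$ such that $\nabla g=0$ and $g(u\otimes-)$ is a scalar. These conditions are given by kernels of $G$-maps, so $M$ is a finite $G$-module. Taking the scalar defines an exact sequence of $G$-modules
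$$ 0\to M'\to M\to\ZZ/p^j\to0, $$
where surjectivity is Lemma~\ref{lem:noneq}.

Let $e_2$ be $e_{d,r}$ or $\bar e_{d,r}$, according as $L$ is even or odd. Put $P'=e_2L^{\otimes N'}$, so that $P'/p=\St_{d,r}$. Applying Proposition~\ref{prop:St}(3) to the modules $p^iM'/p^{i+1}M'$, we may choose $r$ so that $H^1(G;M'\otimes\End P')=0$. Then the identity of $P'/p^j$ lifts to a $G$-invariant element of $M\otimes\End P'$.

This element is a $G$-map $J\otimes P\otimes P'/p^j\to P\otimes P'/p^j$ which is a retraction of $u\otimes1$. It commutes with the $\partial_i$, because they vanish on $P'$. Put $e=e_1\otimes e_2$, which also commutes with the $\partial_i$. Compose our map with the projection $A\to eA=P\otimes P'$ and the inclusion $eA\to A$, and lift the result to a natural map by (\ref{eq:natural}).
\end{proof}

\subsection{The differential on natural maps}

Fix $s\ge2$ and $k\geq 1$. Put $F=I_k^{\wedge s}$, let $h:F\to S$ be the canonical map, and form the cofiber sequence
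$$ F\xrightarrow{h}S\xrightarrow{u}Y\xrightarrow{\kappa}V=\Sigma F. $$
By Section~\ref{sec:Xm} we can write $R_*V=R_*\otimes L$, where $L\cong H_*(V;\Zp)$ is free and concentrated in degrees of the parity of $s+1$.

The map $h$ has filtration $\ge s$, so $S\to S/I_R^{\wedge s}$ extends over $Y$. By (A1) we obtain a class $\rho\in E_s^{0,0}(Y,S)$ with $\rho u=1$. Since $s\ge2$, this is a map of comodules. It gives a splitting $R_*Y=R_*\oplus R_*V$, and we let $\sigma\in E_2^{0,0}(V,Y)$ be the inclusion of the second summand.

In this way $R_*Y=R_*\otimes J$. For a word $A$, let $\mathbf A$ be the corresponding smash product of copies of $Y$ and $V$. Then $R_*\mathbf A=R_*\otimes A$, and each natural map $f:A\to B$ defines a comodule map, that is, a class $f\in E_2^{0,0}(\mathbf A,\mathbf B)$.

\begin{lem}\label{lem:diff}
All natural maps survive to $E_s$. There is a class $z\in E_s^{s,s-1}(V,S)$ such that
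$$ d_s(f)=(z\otimes1_B)\circ\nabla f $$
for every natural map $f:A\to B$.
\end{lem}

\begin{proof}
The classes $u$, $\kappa$ and the symmetries come from maps of spectra, so they are permanent cycles. Suppose that $\sigma$ has survived to $E_r$, where $2\le r\le s$, and put $z_r=\rho\circ d_r(\sigma)$. The Leibniz rule, applied to $\kappa\sigma=1$, $\rho u=1$ and $\rho\sigma=0$, gives
$$ \kappa\, d_r(\sigma)=0,\qquad d_r(\rho)\,u=0,\qquad d_r(\rho)\,\sigma=-z_r. $$
Since $u\rho+\sigma\kappa=1$, it follows that
$$ d_r(\sigma)=uz_r,\qquad d_r(\rho)=-z_r\kappa. $$
If $r<s$ then $d_r(\rho)=0$, so $z_r=0$ and $d_r(\sigma)=0$. By induction $\sigma$ survives to $E_s$, and hence so does every natural map.

Let $z=z_s$. We have $\nabla\sigma=1\otimes u$ and $\nabla\rho=-\kappa$, while $\nabla$ vanishes on $u$, $\kappa$ and the symmetries. So the formula holds for the generators. From the definition of $\nabla$,
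\begin{align*}
\nabla(f'\circ f)&=\nabla f'\circ f+(1\otimes f')\circ\nabla f,\\
\nabla(f\otimes f')&=\nabla f\otimes f'+(\tau\otimes1)\circ(f\otimes\nabla f').
\end{align*}
Therefore $f\mapsto(z\otimes1)\circ\nabla f$ is a derivation for both $\circ$ and $\otimes$. By (A2) the same is true of $d_s$; there are no signs, because natural maps have bidegree $(0,0)$. The formula follows.
\end{proof}

\begin{prop}\label{prop:step}
There is an admissible $X$ such that $h\wedge1_X$ has filtration $\ge s+1$.
\end{prop}

\begin{proof}
Let $[h]\in E_2^{s,s}(F,S)$ represent the class of $h$ in $E_{s+1}$. By (A3) we can choose $j$ with $p^jz=0$ and $p^j[h]=0$. Take $A$, $e$ and $f$ from Proposition~\ref{prop:alg}. Then
$$ \nabla f=p^jf',\qquad f\circ(u\otimes1)=e+p^jf'', $$
where $f'$ and $f''$ are $G$-maps, and so are natural. Lemma~\ref{lem:diff} gives $d_s(f)=p^j(z\otimes1)f'=0$. Thus $f$ survives to $E_{s+1}$.

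In $E_2(F\wedge\mathbf A,\mathbf A)$ we have
$$ f\circ\big((u\circ[h])\otimes1_A\big)=[h]\otimes(e+p^jf'')=[h]\otimes e. $$
The composite $uh$ is null, so $u\circ[h]$ is zero in $E_{s+1}$ by (A1). Hence $[h]\otimes e$ is zero in $E_{s+1}$, and $h\wedge e$ has filtration $\ge s+1$.

Let $X$ be the retract of $\mathbf A$ defined by $e$. Its homology is $eA$, which is free and non-zero. The map $h\wedge1_X$ is a retract of $h\wedge e$.
\end{proof}

\subsection{The annihilation theorem}

\begin{thm}\label{thm:ann}
Let $A$ be a finite spectrum and $B$ any spectrum. Every map $A\to B$ of $MU$-filtration $\ge2$ is negligible.
\end{thm}

\begin{proof}
Since $A$ is finite and $MU=\colim X(m)$, the map has $R$-filtration $\ge2$ for some $R=X(m)$. Fix this $m$. We show, by downward induction on $s$ from $m^3$ to $2$, that every map $A\to B$ with finite source and $R$-filtration $\ge s$ is negligible.

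Such a map factors through $h\wedge1_B$, where $h:I_k^{\wedge s}\to S$ is the canonical map and $k$ is large. It is therefore enough to show that $h$ is negligible. For $s=m^3$ this is Corollary~\ref{cor:high}. For $2\le s<m^3$, Proposition~\ref{prop:step} and the inductive hypothesis show that $h\wedge1_X$ is negligible for an admissible $X$. Hence so is $h$.
\end{proof}

\begin{rmk}\label{rmk:sharp}
Let $X\neq0$ be a $2$-local finite spectrum, and let $i\geq0$ be the largest integer such that $\mathrm{Sq}^i$ is non-zero on $H^*X$. By the Cartan formula, $\mathrm{Sq}^{i+1}$ is non-zero on $H^*(M(2)\wedge X)$ and $\mathrm{Sq}^{i+2}$ is non-zero on $H^*(C\eta\wedge X)$. So neither complex is a wedge of suspensions of $X$, and both $2\wedge1_X$ and $\eta\wedge1_X$ are essential. In particular the theorem fails in filtration $1$.
\end{rmk}

\section{Annihilation by telescopes}\label{sec:tel}

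In this section we remove the hypothesis on the filtration, at the cost of inverting $v_n$. We first solve the problem $K(n)$-locally, and then use Theorem~\ref{thm:ann} to lift the solution.

\subsection{A $K(n)$-local analog of $Z$}

The object constructed next is a form of Morava $K$-theory descended to an open subgroup of $\GG_n$. It is modeled on the description of $(E_2)_*Z$ as a coinduced module in \cite[Sec.~4]{BBBCX}.

\begin{prop}\label{prop:local}
Let $f:A\to B$ be a map of finite spectra with $K(n)_*f=0$. There is a non-zero small $K(n)$-local spectrum $T$ such that $f\wedge1_T$ is null.
\end{prop}

\begin{proof}
Fix a type $n$ complex $F$. Write $R_i=E_n^{hU_i}$ and $R_\infty=E_n$. The map $\colim R_i\to R_\infty$ is a $K(n)$-equivalence of $E(n)$-local spectra, so it becomes an equivalence after smashing with $F$.

Call an $R_i$-module \emph{$F$-finite} if it is built from $R_i\wedge F$ by finitely many shifts and cofibers. For $F$-finite $R_i$-modules $M$ and $M'$, write $M_k=R_k\wedge_{R_i}M$. The map
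\begin{equation}\label{eq:descent}
\colim_k\,[M_k,M'_k]^{R_k}_*\to[M_\infty,M'_\infty]^{R_\infty}_*
\end{equation}
is an isomorphism when $M=M'=R_i\wedge F$, and hence in general by the five lemma. By induction on the number of cofibers, every $F$-finite $E_n$-module is then of the form $M_\infty$ for some $i$ and some $F$-finite $M$.

Let $K_n=E_n/(p,u_1,\dots,u_{n-1})$. This is an associative $E_n$-ring spectrum \cite{Strickland}, and its homology theory is obtained from $K(n)$ by an extension of graded fields. Thus the image of $f$ in $\pi_0(DA\wedge B\wedge K_n)$ is zero. Using the product on $K_n$, we see that $f\wedge1_{K_n}$ is null as a map of $E_n$-modules.

The module $K_n\wedge F$ is $F$-finite and non-zero. Choose an $F$-finite $R_i$-module $M$ with $M_\infty\simeq K_n\wedge F$. By (\ref{eq:descent}), applied to $A\wedge M$ and $B\wedge M$, the map $f\wedge1_{M_k}$ is null for some finite $k$. Put $T=M_k$. It is non-zero because its base change to $E_n$ is. It is small because it is built from $R_k\wedge F$, which is the smash product of a dualizable object and a small one.
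\end{proof}

\subsection{Lifting to the telescope}

\begin{lem}\label{lem:compare}
Let $A$ and $B$ be finite.
\begin{enumerate}
\item For each map $g:A\to L_nB$ there is an admissible $X$ such that $g\wedge1_X$ lifts to $L_n^fB\wedge X$.
\item A map $A\to L_n^fB$ which becomes null in $L_nB$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$ be the fiber of $L_n^fB\to L_nB$. Then $MU\wedge C=0$, so $I_{MU}^{\wedge2}\wedge C\to C$ is an equivalence. By Theorem~\ref{thm:ann}, every map from $A$ to $C$ or to $\Sigma C$ is negligible. In (1), the obstruction to a lift is a map $A\to\Sigma C$. In (2), the given map factors through $C$.
\end{proof}

\begin{thm}\label{thm:tel}
Let $f:A\to B$ be a map of finite spectra with $K(n)_*f=0$. There is a finite spectrum $W$ of type $n$ such that $f\wedge1_{\widehat W}$ is null.
\end{thm}

\begin{proof}
Take $T$ from Proposition~\ref{prop:local}. It is the image of an idempotent $\epsilon$ of $L_nW_0$, for some type $n$ complex $W_0$. By Lemma~\ref{lem:compare}(1) and (\ref{eq:Salpha}), there are an admissible $X$ and a map of finite spectra
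$$ W_0\wedge X\to S_\alpha\wedge W_0\wedge X $$
whose $E(n)$-localization is $(1-\epsilon)\wedge1_X$. Its cofiber $W_1$ is finite and $K(n-1)$-acyclic, and
$$ L_nW_1\simeq(T\vee\Sigma T)\wedge X. $$
Hence $W_1$ has type $n$, and $f\wedge1_{L_nW_1}$ is null.

By Lemma~\ref{lem:compare}(2), the map $A\wedge W_1\to L_n^f(B\wedge W_1)$ induced by $f$ becomes null after smashing with an admissible $X'$. Put $W=W_1\wedge X'$ and apply $L_n^f$.
\end{proof}

For example, at every height $n\geq1$ there is a $2$-local telescope whose identity map has order $2$. By Remark~\ref{rmk:sharp}, no finite spectrum has this property.

\section{Construction of the self maps}\label{sec:self}

We first construct the map on a telescope, and then show that it has a finite model.

\subsection{The self map of a telescope}

\begin{prop}\label{prop:phi}
There are a type $n$ complex $W$ and a map $\phi:\Sigma^{|v_n|}\widehat W\to\widehat W$ which induces multiplication by $v_n$ on $K(n)_*\widehat W$. Moreover, for some $N\geq1$, the map $\phi^N$ is induced by a $v_n^N$-self map $v$ of $W$.
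\end{prop}

\begin{proof}
Let $Y$ be the $|v_n|$-skeleton of $BP$, for a cell structure with only even cells. Let $u:S\to Y$ be the bottom cell, and let $w:S^{|v_n|}\to Y$ be a lift of $v_n$. The module $BP_*Y$ is a summand of $BP_*BP$, and $\eta_R(v_n)\equiv v_n$ modulo $(p,v_1,\dots,v_{n-1})$. So the Hurewicz images satisfy
\begin{equation}\label{eq:hur}
[w]\equiv v_n[u]\mod (p,v_1,\dots,v_{n-1})BP_*Y.
\end{equation}

Since $K(n)_*u$ is injective, Theorem~\ref{thm:tel} applies to the map from the fiber of $u$ to $S$. We obtain a type $n$ complex $W$ and a retraction $\mu:Y\wedge\widehat W\to\widehat W$ of $u\wedge1$. Define
$$ \phi:=\mu\circ(w\wedge1). $$
The $BP$-module structure of $K(n)$ gives a pairing
$$ BP_*Y\otimes_{BP_*}K(n)_*\widehat W\to K(n)_*(Y\wedge\widehat W). $$
For $y\in K(n)_*\widehat W$, equation (\ref{eq:hur}) then gives
$$ \phi_*(y)=\mu_*([w]\otimes y)=v_n\,\mu_*([u]\otimes y)=v_ny. $$

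By \cite[Thm.~9 and Sec.~3]{HS}, $W$ has a $v_n^k$-self map $v$ which is central in $[W,W]_*$ and zero on $K(i)_*W$ for $i\neq n$. We have $[\widehat W,\widehat W]_*=v^{-1}[W,W]_*$. Write $\phi^k-v=v^{-a}\theta$, with $a\geq0$ and $\theta\in[W,W]_*$. Then $v\theta$ has positive degree and is zero in every Morava $K$-theory, so it is nilpotent \cite[Thm.~3]{HS}. Thus $\phi^k-v$ is nilpotent. It commutes with $v$ and is killed by a power of $p$. By the binomial theorem, $\phi^{kp^b}=v^{p^b}$ for large $b$. Replace $v$ by $v^{p^b}$.
\end{proof}

\subsection{Finite models}

Let $S[t]=\bigvee_{i\ge0}S^{i|v_n|}$ be the free associative $S$-algebra on a class $t$ of degree $|v_n|$. We work in the homotopy category of left $S[t]$-modules. Let $\cP$ be the class of compact modules $M$ such that
\begin{itemize}
\item the underlying spectrum of $M$ is finite and $K(n-1)$-acyclic, and
\item $t$ acts nilpotently on $K(i)_*M$ for each $i>n$.
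\end{itemize}
This class is closed under shifts, cofibers, and smash products with finite spectra. Let $\widehat\cP$ be the class of modules equivalent to $L_n^fM$ for some $M\in\cP$. The doubling trick in the next lemma is Thomason's \cite{Thomason}.

\begin{lem}\label{lem:double}
If $M$ lies in the thick subcategory generated by $\widehat\cP$, then $M\vee\Sigma M\in\widehat\cP$.
\end{lem}

\begin{proof}
Let $M',M''\in\cP$. By compactness and (\ref{eq:Salpha}), any map $L_n^fM'\to L_n^fM''$ is the localization of a map $M'\to S_\alpha\wedge M''$. So $\widehat\cP$ is closed under cofibers, as well as shifts. It follows that $M$ is a retract of an object of $\widehat\cP$. The cofiber of the complementary idempotent is $M\vee\Sigma M$.
\end{proof}

\begin{thm}\label{thm:period}
For every $n\ge1$ there is a finite spectrum $Z_n$ of type $n$ with a $v_n^1$-self map.
\end{thm}

\begin{proof}
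Take $W$, $\phi$, $N$ and $v$ from Proposition~\ref{prop:phi}. On a module $S[t]\wedge T$, right multiplication by $t$ is an endomorphism which commutes with the self maps of $T$. Define modules by the cofiber sequences
\begin{gather*}
\Sigma^{N|v_n|}S[t]\wedge W\xrightarrow{\,t^N-v\,}S[t]\wedge W\to M_0,\\
\Sigma^{|v_n|}S[t]\wedge\widehat W\xrightarrow{\,t-\phi\,}S[t]\wedge\widehat W\to M.
\end{gather*}
Both maps are monic polynomials in $t$, so they are injective in every homology theory. Hence the underlying spectrum of $M_0$ is $\bigvee_{0\le i<N}\Sigma^{i|v_n|}W$, and $t^N$ acts on its homology as $v$. This shows that $M_0\in\cP$. Likewise $K(n)_*M\cong K(n)_*W\neq0$, with $t$ acting as multiplication by $v_n$.

Put $g=\sum_{i=0}^{N-1}t^i\phi^{N-1-i}$. On $S[t]\wedge\widehat W$ we have
$$ (t-\phi)g=g(t-\phi)=t^N-v. $$
In the Verdier quotient by the thick subcategory generated by $L_n^fM_0$, the map $t^N-v$ is invertible, and therefore so is $t-\phi$. Thus $M$ lies in that thick subcategory.

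By Lemma~\ref{lem:double} there is a module $Z_n\in\cP$ with $L_n^fZ_n\simeq M\vee\Sigma M$. Its underlying spectrum is finite of type $n$. The map
$$ t:\Sigma^{|v_n|}Z_n\to Z_n $$
is multiplication by $v_n$ on $K(n)_*Z_n$, and is nilpotent on $K(i)_*Z_n$ for $i\neq n$.
\end{proof}

\section{Discussion of the Hurewicz image}\label{sec:hurewicz}

We finish by applying the annihilation theorem to the zero line of the Adams--Novikov spectral sequence. A class in $MU_*T$ is \emph{spherical} if it comes from $\pi_*T$. For $x\in MU_*T$ and a finite spectrum $A$, let $x_A$ be the image of $x$ in $MU_*(T\wedge\End A)$.

\begin{prop}\label{prop:real}
Let $T$ be any spectrum, and let $x\in MU_kT$ be a primitive with $d_2(x)=0$. Then $x_X$ is spherical for some admissible $X$.
\end{prop}

\begin{proof}
The obstruction to $x$ being spherical is its boundary $S^{k-1}\to I_{MU}\wedge T$. Since $x$ survives to $E_3$, the boundary lifts to $I_{MU}^{\wedge3}\wedge T$. So it has filtration $\ge2$, and it is negligible by Theorem~\ref{thm:ann}.
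\end{proof}

When $T$ is a ring spectrum, the factor $X$ can be traded for a power of $x$. The argument is adapted from the proof in \cite[Sec.~3]{HS} that having a $v_n$-self map is a generic property.

\begin{thm}\label{thm:power}
Let $Q$ be a homotopy commutative and associative ring spectrum, and let $x\in MU_*Q$ be a homogeneous primitive. Then $x^N$ is spherical for some $N\ge1$.
\end{thm}

\begin{proof}
We may assume that $x$ has even degree. By (A2) and (A3), after passing to a power we may also assume that $d_2(x)=0$. Let $\mathcal T$ be the class of finite spectra $A$ for which some power of the central element $x_A$ is spherical. By Proposition~\ref{prop:real}, $\mathcal T$ contains a complex of type $0$. It is closed under shifts and retracts. If it is closed under cofibers, then it contains $S$ by the thick subcategory theorem \cite[Thm.~7]{HS}, and we are done.

Consider a cofiber sequence $A\xrightarrow{g}B\xrightarrow{i}C\xrightarrow{\kappa}\Sigma A$ with $A,B\in\mathcal T$. Choose $a\in[A,Q\wedge A]_*$ and $b\in[B,Q\wedge B]_*$ with Hurewicz images $x_A^N$ and $x_B^N$. In the homotopy of the ring spectrum $Q\wedge\End B\wedge(\End A)^{op}$, the images of $a$ and $b$ commute and have the same Hurewicz image. Their difference is torsion by (A3) and nilpotent by \cite{DHS}. So after passing to a common power, we may assume that they are equal. This ring acts on $[A,Q\wedge B]_*$, and evaluating on $g$ gives $bg=ga$.

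There is therefore a class $c\in[C,Q\wedge C]_*$ with $ci=ib$ and $\kappa c=a\kappa$. Let $[c]$ be its Hurewicz image, and put $\theta=x_C^N-[c]$. Then $\theta i=0$ and $\kappa\theta=0$. The first equation shows that $\theta$ factors through $\kappa$, and the second then gives $\theta^2=0$. The class $\theta$ is primitive, so by (A3) some multiple $k\theta$, with $k\geq1$, is spherical. Since $\theta$ commutes with $[c]$, the class
$$ x_C^{Nk}=[c]^k+[c]^{k-1}\cdot k\theta $$
is spherical. Thus $C\in\mathcal T$.
\end{proof}

\end{document}
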